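\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\jb}[1]{\langle#1\rangle}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\SL}{\sqrt{\mathcal{L}}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Hs}{\mathcal{H}^s}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\keywords{Schr\"odinger operators, convex potentials, spectral multipliers, Bochner--Riesz means, H\"older spaces, Morawetz estimates}
\subjclass[2020]{42B15, 35J10, 35P10, 35B65}

\begin{document}

\title[Sharp multipliers for convex potentials]{Sharp multiplier theorems for Schr\"odinger operators with convex potentials via a force criterion}
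\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove H\"ormander's multiplier theorem, with $s>n/2$ derivatives in $L^2$, for $-\Delta+V$ in $\Real^n$, $n\geq3$, and every convex potential $V\geq0$. The Bochner--Riesz means are bounded in $L^1$ above the index $(n-1)/2$ and are of weak type $(1,1)$ at that index. These orders are optimal and the constants do not depend on $V$. We also obtain regularity estimates in H\"older spaces. Everything follows from one inequality for the force $\nabla V$, which applies as well to confining Lipschitz potentials and to many-body Coulomb repulsion.
\end{abstract}

\maketitle

\section{Introduction and statement of the results}

A basic question about an elliptic operator is how smooth a function of it must be in order to preserve Lebesgue and H\"older spaces. The answer also governs the convergence of its eigenfunction expansions. We study this question for
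$$\L:=-\Delta+V,\qquad V\geq0,\qquad\hbox{in}~\Real^n,~n\geq3.$$

When $V$ is in a reverse H\"older class $RH_q$, T. Ma, P. R. Stinga, J. L. Torrea and C. Zhang \cite{MSTZ} used a $T1$ criterion to show that the multipliers of Laplace transform type preserve the H\"older spaces $BMO^\alpha_\L$. Those multipliers are analytic. To measure finite smoothness, fix $\psi\in C_c^\infty(\frac14,1)$ with $\sum_{j\in\mathbb Z}\psi(2^{-j}\tau)=1$ for $\tau>0$, and set
$$\norm{m}_{\Hs}:=\sup_{t>0}\norm{\psi\,m(t\,\cdot)}_{H^s(\Real)},$$
where $H^s$ is the $L^2$-Sobolev space. For $V=0$, H\"ormander's theorem says that $m(\SL)$ is of weak type $(1,1)$ if this norm is finite for some $s>n/2$. For general $V\geq0$, W. Hebisch \cite{Hebisch} proved the same with $s>(n+1)/2$. The extra half derivative is visible in the Bochner--Riesz means
$$S_R^\delta:=\big(1-R^{-2}\L\big)_+^\delta,\qquad R>0.$$
The general theory bounds them in $L^1$ for $\delta>n/2$, while the Euclidean critical index is $(n-1)/2$.

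Our main result removes this half derivative for all convex potentials. It comes from a criterion that we call the \emph{force condition}, see Definition \ref{Defn:force}. Roughly, it asks that an approximate eigenfunction $u$ of energy $\lambda^2$, supported in a ball, satisfy
$$\int|\nabla V|\,u^2\,dx\leq C\,\frac{\lambda^2}{\ell}\int u^2\,dx,$$
where $\ell$ is the thickness of the classically allowed region $\{V<\lambda^2\}$ in that ball.

\begin{thm}[Force criterion]\label{Thm:criterion}
Let $V$ satisfy the force condition with constant $A$, and let $s>n/2$. The following statements hold with $C=C(n,s,A)$.
\begin{enumerate}[(a)]
\item If $F$ is even and supported in $[-1,1]$, then
$$\big\|F(\SL/R)\big\|_{L^p\to L^p}\leq C\norm{F}_{H^s},\qquad R>0,~1\leq p\leq\infty.$$
In particular, $S_R^\delta$ is bounded in $L^1$ and $L^\infty$, uniformly in $R$, for $\delta>\frac{n-1}2$.
\item $\|m(\SL)\|_{L^1\to L^{1,\infty}}\leq C\norm{m}_{\Hs}$. Hence $m(\SL)$ is bounded in $L^p$, $1<p<\infty$, whenever $\norm{m}_{\Hs}<\infty$.
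\item $\|S_R^{(n-1)/2}\|_{L^1\to L^{1,\infty}}\leq C$ for every $R>0$.
\end{enumerate}
\end{thm}

The thresholds $n/2$ and $(n-1)/2$ cannot be lowered for any such $V$, see Remark \ref{Rem:sharp}.

For the H\"older version put $Q_t:=t\SL\,e^{-t\SL}$ and $[f]_\alpha:=\sup_{t>0}t^{-\alpha}\norm{Q_tf}_\infty$.

\begin{thm}[H\"older estimates]\label{Thm:Holder}
Let $V$ satisfy the force condition with constant $A$. Let $s>n/2$, $0<\alpha<1$ and $\norm{m}_{\Hs}<\infty$. Then
$$[m(\SL)f]_\alpha\leq C(n,s,\alpha,A)\norm{m}_{\Hs}[f]_\alpha,\qquad f\in L^2(\Real^n).$$
If also $0\not\equiv V\in RH_q$ for some $q>n$, then $m(\SL)$ is bounded in $BMO^\alpha_\L$.
\end{thm}

The principal application is the following.

\begin{thm}[Convex potentials]\label{Thm:convex}
Every convex function $V:\Real^n\to[0,\infty)$ satisfies the force condition with a constant that depends only on $n$. Thus Theorems \ref{Thm:criterion} and \ref{Thm:Holder} apply to all these potentials. Moreover, if $\L\phi=\lambda^2\phi$ and $\norm{\phi}_2=1$, then
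\begin{equation}\label{sup bound}
\norm{\phi}_\infty^2\leq C_n\,\frac{\lambda^{n-1}}{\operatorname{inradius}\{V<\lambda^2\}}.
\end{equation}
\end{thm}

No smoothness, growth or doubling is assumed, and the spectrum need not be discrete. Examples are any norm on $\Real^n$, $\sum_i|x_i|^{\kappa_i}$ with $\kappa_i\geq1$, $e^{x_1}$, $e^{|x|^2}$, and all nonnegative convex polynomials. For $V=|x|^2$, \eqref{sup bound} is the optimal bound $C\lambda^{n-2}$, see \cite{KT}.

The criterion is not restricted to convex potentials. We write $\jb{x}=(1+|x|^2)^{1/2}$.

\begin{thm}\label{Thm:others}
The conclusions of Theorem \ref{Thm:criterion} hold in the following cases.
\begin{enumerate}[(i)]
\item $V=V_0+W\geq0$, where $V_0$ is locally Lipschitz and, for some $\kappa\geq1$ and $c,C>0$,
$$V\geq c|x|^\kappa-C,\qquad|\nabla V_0|\leq C\jb{x}^{\kappa-1},\qquad|W|\leq C\jb{x}^{\kappa/2-1},$$
with $W=0$ if $\kappa<2$.
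\item $x=(x_1,\ldots,x_M)\in(\Real^3)^M$ and $V=U+\sum_{i<j}|x_i-x_j|^{-1}$, where $U$ is zero or a potential as in (i).
\end{enumerate}
\end{thm}

Let us compare with earlier work. X. T. Duong, E. M. Ouhabaz and A. Sikora \cite{DOS} obtained the order $s>n/2$ for all $V\geq0$ with $W^{s,\infty}$ in place of $H^s$. For Bochner--Riesz means this again gives only $\delta>n/2$; see also the discussion in \cite{Ouhabaz}. The index $(n-1)/2$ for the harmonic oscillator, $n\geq2$, is due to S. Thangavelu, see \cite{Thangavelu}. Sharp results for inverse square and scattering potentials, and for $V\sim|x|^2$ with bounded second derivatives, are in \cite{COSY}. The weak type endpoint for the last class is in \cite{CLWY}. Recently D. Fan and Z. Liu \cite{FL} proved the endpoint, also for operator-valued functions, when $V_0$ in (i) is a positive homogeneous polynomial and $n\geq2$. Theorem \ref{Thm:others}(i) contains their scalar weak type estimate when $n\geq3$.

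For growing potentials these results use explicit eigenfunctions, or cluster estimates of the kind found in \cite{KT,KTZ}. They require a potential with derivative bounds and the same growth in all directions, up to a lower order term. The new point here is a compensation that needs neither. If the allowed region has thickness $\ell$ in a ball of radius $r$, then our bound for a spectral window of length $1/r$ is worse than the Euclidean one by the factor $r/\ell$. The kernel of the multiplier, however, essentially occupies only the fraction $\ell/r$ of the ball. For convex $V$ both factors are controlled by the same inradius, and they cancel.

We use several known tools. Positive commutators go back to C. Morawetz \cite{Morawetz} and R. Lavine \cite{Lavine}; see \cite{PV} for the stationary setting. Lemma \ref{Lem:allowed} is a local form of the $L^1$ maximal inequality (see \cite{AB}), combined with Peetre's maximal function. The decomposition used at the endpoint is that of M. Christ \cite{Christ} and T. Tao \cite{Tao}, in the form given in \cite{COSY}.

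Theorem \ref{Thm:convex} is false for $n=1$, where the harmonic oscillator has critical index $1/6$ \cite{Thangavelu}. We do not settle the case $n=2$, nor do we determine the critical index for a fixed $p\in(1,\infty)$.

Section \ref{Section:kernels} contains the facts that are valid for all nonnegative potentials. The criterion is proved in Section \ref{Section:proofs} and verified in Section \ref{Section:applications}. The letter $C$ stands for a constant whose value may vary from line to line.

\section{Spectral kernels and the allowed region}\label{Section:kernels}

In this section $V\geq0$ is locally bounded, and no constant depends on $V$. The heat kernel $p_t(x,y)$ of $\L$ is continuous and is dominated by the classical one. Let $\mu_y$ be $e^{2\tau^2}$ times the spectral measure of $\SL$ associated with the vector $p_1(\cdot,y)$. Then $\int e^{-t\tau^2}d\mu_y(\tau)=p_t(y,y)$, so
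\begin{equation}\label{crude}
\mu_y([0,R])\leq CR^n,\qquad R>0.
\end{equation}

Multipliers are always extended to $\Real$ as even functions. If $|F(\tau)|\leq C\jb{\tau}^{-n}$, then $F(\SL)$ maps $L^1$ into $L^2$ and has a symmetric kernel $K_F$. Here $K_F(\cdot,y)$ is the $L^2$-limit of $F(\SL)p_t(\cdot,y)$ as $t\to0$, uniformly in $y$. For two such multipliers,
$$K_{FG}(\cdot,y)=G(\SL)K_F(\cdot,y),\qquad\big(K_F(\cdot,y),K_G(\cdot,y)\big)_{L^2}=\int F\overline G\,d\mu_y.$$
The wave equation for $\L$ has propagation speed at most one \cite{Sikora}. Therefore
\begin{equation}\label{speed}
\supp\widehat F\subset[-r,r]\quad\Longrightarrow\quad\supp K_F(\cdot,y)\subset\overline{B}(y,r).
\end{equation}
Decomposing $\widehat F$ dyadically and using \eqref{crude} and \eqref{speed}, one gets the standard bound
\begin{equation}\label{Schwartz}
|K_F(x,y)|\leq C_{F,N}\jb{x-y}^{-N},\qquad N>0,
\end{equation}
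for every even Schwartz function $F$.

The next lemma lets us discard the region where $V$ is large, both in the source and in the target.

\begin{lem}[Reduction to the allowed region]\label{Lem:allowed}
There exists $\Lambda=\Lambda(n)\geq2$ such that the following holds for every measurable set $\Omega\supset\{V<\Lambda^2\}$.
\begin{enumerate}[(a)]
\item If $u\in L^2$ and $u=\chi_{[0,2]}(\SL)u$, then
$$|u(x)|\leq C\int_\Omega\jb{x-z}^{-2n-2}|u(z)|\,dz.$$
\item For the same $u$ we have $\norm{u}_{L^{1,\infty}}\leq C\norm{u\chi_\Omega}_{L^{1,\infty}}$.
\item For each $f\in L^1$ there is $\tilde f$ vanishing outside $\Omega$, with $\|\tilde f\|_1\leq C\norm{f}_1$, such that $F(\SL)\tilde f=F(\SL)f$ for every bounded $F$ supported in $[-1,1]$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $N=2n+2$ and $\eta(z)=\jb{x-z}^{-N}$. Both $u$ and $\L u$ are obtained from $u$ by fixed multipliers in $C_c^\infty$. Thus \eqref{Schwartz} gives
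$$|u(x)|+\int\eta|\L u|\leq C\int\eta|u|<\infty.$$
By Kato's inequality \cite{Kato}, $V|u|\leq\Delta|u|+|\L u|$ in the sense of distributions. We test it with $\eta$ times cutoffs that increase to $1$. Since $|\nabla\eta|+|\Delta\eta|\leq C\eta$, we get
\begin{equation}\label{Kato}
\int\eta V|u|\leq C_0\int\eta|u|.
\end{equation}
If $\Lambda^2\geq2C_0$, then $\int_{\Omega^c}\eta|u|\leq\frac12\int\eta|u|$, and \textit{(a)} follows.

For \textit{(b)}, let $u^*(x)=\sup_z\jb{x-z}^{-N}|u(z)|$, which is finite because $u$ is bounded. By \textit{(a)} and the inequality $\jb{x-z}\leq2\jb{x-x'}\jb{x'-z}$,
$$u^*(x)\leq C\int_\Omega\jb{x-z}^{-N}|u(z)|\,dz\leq Cu^*(x)^{1/2}\int_\Omega\jb{x-z}^{-n-1}|u(z)|^{1/2}\,dz.$$
Hence $|u|^{1/2}\leq C\jb{\cdot}^{-n-1}*(|u|^{1/2}\chi_\Omega)$. Convolution with an integrable function is bounded in $L^{2,\infty}$, which proves \textit{(b)}.

For \textit{(c)}, take an even $\Psi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and let $Tf=\chi_{\Omega^c}\Psi(\SL)f$. Apply \eqref{Kato} to $u=\Psi(\SL)f$ and integrate in $x$. With \eqref{Schwartz} this yields $\norm{Tf}_1\leq C\Lambda^{-2}\norm{f}_1$. Enlarge $\Lambda$ so that $\norm{T}_{L^1\to L^1}\leq\frac12$, and put
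$$\tilde f=\chi_\Omega\Psi(\SL)(I-T)^{-1}f=\big(\Psi(\SL)-T\big)(I-T)^{-1}f.$$
As $F\Psi=F$, we have $F(\SL)\tilde f=F(\SL)f$.
\end{proof}

\section{The force condition and proofs of the main results}\label{Section:proofs}

\subsection{The force condition and spectral clusters}

Let $V=V_0+W\geq0$, where $V_0$ is real and locally Lipschitz and $W$ is locally bounded. The term $W$ is needed only for Theorem \ref{Thm:others}. Given a ball $B=B(y,r)$, numbers $\lambda\geq1/r$ and $0\leq E\leq\lambda^2$, and a real function $u\in C_c^\infty(B)$, we write
$$f=(\L-E)u,\qquad\N^2=\lambda^2\norm{u}_2^2+r^2\norm{f}_2^2.$$
For $0\leq\ell\leq r$ consider the inequality
\begin{equation}\label{force}
\ell\int|\nabla V_0|\,u^2+\ell^2\norm{Wu}_2^2\leq A\,\N^2,\qquad\hbox{for all such $u$ and $E$}.
\end{equation}

\begin{defn}\label{Defn:force}
We say that $V$ satisfies the \emph{force condition} with constant $A$ if for every $\lambda>0$ there is an open convex set $\Omega_\lambda\supset\{V<\lambda^2\}$ such that \eqref{force} holds, for every ball $B$ of radius $r\geq1/\lambda$, with
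$$\ell=r\,\frac{|B\cap\Omega_\lambda|}{|B|}.$$
\end{defn}

Inequality \eqref{force} is unchanged when $V$, $r$, $\ell$, $\lambda$ are replaced by $R^{-2}V(\cdot/R)$, $Rr$, $R\ell$, $\lambda/R$. So the force condition is invariant under dilations, with the same constant.

We need two computations. First, since $\lambda r\geq1$,
\begin{equation}\label{energy}
\norm{\nabla u}_2^2+\int Vu^2=E\norm{u}_2^2+\int fu\leq2\N^2.
\end{equation}
Second, for a smooth real function $a$, integration by parts gives
\begin{equation}\label{commutator}
\begin{aligned}
\int(f-Wu)\big(2\nabla a\cdot\nabla u+u\Delta a\big)&=2\int D^2a(\nabla u,\nabla u)-\frac12\int u^2\Delta^2a\\
&\quad-\int u^2\,\nabla a\cdot\nabla V_0.
\end{aligned}
\end{equation}

Fix an even Schwartz function $g\geq0$ with $g\geq1$ on $[-2,2]$ and $\supp\widehat g\subset[-\frac14,\frac14]$. Set
$$G_{r,\sigma}(\tau)=g(r(\tau-\sigma))+g(r(\tau+\sigma)).$$

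\begin{prop}[Cluster estimate]\label{Prop:cluster}
Suppose that \eqref{force} holds for $B=B(y,r)$, some $\lambda\geq1/r$ and some $0<\ell\leq r$. Then
$$\mu_y\big([\sigma-1/r,\sigma+1/r]\big)\leq C(n,A)\,\frac{\lambda^{n-1}}{\ell},\qquad0\leq\sigma\leq\lambda.$$
\end{prop}

\begin{proof}
After a dilation, $\lambda=1$ and $r\geq1$. Take $a(x)=\jb{x-y}$ in \eqref{commutator}. This function is convex, $|\nabla a|\leq1$, $0\leq\Delta a\leq n$, and
$$-\Delta^2a=\frac{(n-1)(n-3)}{a^3}+\frac{6(n-3)}{a^5}+\frac{15}{a^7}\geq\frac{15}{a^7},$$
because $n\geq3$. By \eqref{energy} and \eqref{force},
\begin{equation}\label{Morawetz}
\int_{B(y,1)}u^2\leq C\int|\nabla V_0|\,u^2+C\big(\norm{f}_2+\norm{Wu}_2\big)\N\leq\frac{C}{\ell}\,\N^2.
\end{equation}
By density this holds for all real $u\in H^2(\Real^n)$ with compact support in $B$.

Let $G=G_{r,\sigma}$, $E=\sigma^2$ and $u=K_{Gg}(\cdot,y)$. Then $u$ is real and belongs to the domain of $\L$. By \eqref{speed} it is supported in $\overline B(y,r/2)$, so it is in $H^2$. The function $K_g(\cdot,y)$ is supported in $B(y,1)$ and has bounded $L^2$ norm. Thus
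$$J:=\int Gg^2\,d\mu_y=\big(u,K_g(\cdot,y)\big)_{L^2}\leq C\norm{u}_{L^2(B(y,1))}.$$
For $\tau\geq0$ and $w=r|\tau-\sigma|$ we have $G(\tau)\leq C(1+w)^{-4}$ and $r|\tau^2-\sigma^2|\leq w(2+w)$. Hence
$$\N^2=\int G^2g^2\big(1+r^2(\tau^2-\sigma^2)^2\big)\,d\mu_y\leq CJ.$$
Now \eqref{Morawetz} gives $J^2\leq CJ/\ell$, that is, $J\leq C/\ell$. It remains to note that $Gg^2\geq1$ on $[\sigma-1/r,\sigma+1/r]\cap[0,\infty)$.
\end{proof}

For the rest of this section $V$ satisfies the force condition, and
$$\Omega=\Omega_\Lambda,\qquad v(y,r)=|B(y,r)\cap\Omega|,$$
with $\Lambda$ as in Lemma \ref{Lem:allowed}. Let $r=2^j$, $j\geq0$, and divide $[0,2]$ into intervals $I$ of length $1/r$. Proposition \ref{Prop:cluster} with $\lambda=\Lambda$ gives $v(y,r)\mu_y(I)\leq Cr^{n-1}$. On $[2,\infty)$ we use \eqref{crude} and $v(y,r)\leq Cr^n$. Altogether, for every $y\in\Real^n$,
\begin{equation}\label{Plancherel}
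v(y,r)\norm{K_F(\cdot,y)}_2^2\leq Cr^{n-1}\sum_I\sup_I|F|^2+Cr^n\sup_{\tau\geq2}|\tau^nF(\tau)|^2.
\end{equation}

\subsection{Proofs of Theorems \ref{Thm:criterion} and \ref{Thm:Holder}}

\begin{prop}\label{Prop:L1}
Let $0<\varepsilon\leq1$ and $s>n/2+\varepsilon$. If $F$ is even and supported in $[-1,1]$, then for all $R>0$ and $y\in\Real^n$,
$$\int|K_{F(\cdot/R)}(x,y)|\,(1+R|x-y|)^\varepsilon\,dx\leq C\norm{F}_{H^s}.$$
\end{prop}

\begin{proof}
We may assume $R=1$. Write $F=\sum_{j\geq0}F_j$ by means of an even smooth dyadic partition of unity on the Fourier side, with $\supp\widehat{F_j}\subset[-2^j,2^j]$. For $r=2^j$,
$$\sum_I\sup_I|F_j|^2\leq C\big(r\norm{F_j}_2^2+r^{-1}\|F_j'\|_2^2\big)\leq Cr^{1-2s}\norm{F}_{H^s}^2.$$
Since $F$ is supported in $[-1,1]$, we also have $|\tau^nF_j(\tau)|\leq C_Nr^{-N}\norm{F}_2$ for $\tau\geq2$ and every $N$. So the series converges in $L^2(\mu_y)$, and \eqref{Plancherel} yields
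$$v(y,2^j)\|K_{F_j}(\cdot,y)\|_2^2\leq C2^{j(n-2s)}\norm{F}_{H^s}^2.$$
Apply Lemma \ref{Lem:allowed}\textit{(a)} to $u=K_F(\cdot,y)$, and then \eqref{speed} and the Cauchy--Schwarz inequality:
\begin{align*}
\int|K_F(x,y)|\jb{x-y}^\varepsilon\,dx&\leq C\int_\Omega|K_F(z,y)|\jb{z-y}^\varepsilon\,dz\\
&\leq C\sum_{j\geq0}2^{j\varepsilon}v(y,2^j)^{1/2}\|K_{F_j}(\cdot,y)\|_2\leq C\norm{F}_{H^s}.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:criterion}(a) and (b)]
Part \textit{(a)} follows from Proposition \ref{Prop:L1} and the symmetry of the kernel. The function $(1-\tau^2)_+^\delta$ is in $H^s$ for $s<\delta+\frac12$, which gives the claim about $S_R^\delta$.

For \textit{(b)} we use the theorem of X. T. Duong and A. McIntosh \cite{DM} in the following form. Suppose that $T$ is bounded in $L^2$ and that the kernels $k_r$ of $T(I-e^{-r^2\L})$ satisfy
$$\int_{|x-y|>r}|k_r(x,y)|\,dx\leq C_1,\qquad r>0,~y\in\Real^n.$$
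Then $\norm{T}_{L^1\to L^{1,\infty}}\leq C(C_1+\norm{T}_{L^2\to L^2})$.

Let $m_j(\tau)=\psi(2^{-j}\tau)m(\tau)$, $j\in\mathbb Z$. The $H^s$ norm of $m_j(2^j\tau)\big(1-e^{-(2^jr\tau)^2}\big)$ is at most $C\min\{1,(2^jr)^2\}\norm{m}_{\Hs}$. By Proposition \ref{Prop:L1}, every finite sum $T$ of the operators $m_j(\SL)$ satisfies the condition above with
$$C_1=C\norm{m}_{\Hs}\,\sup_{r>0}\sum_{j\in\mathbb Z}\min\{1,(2^jr)^2\}(1+2^jr)^{-\varepsilon}\leq C\norm{m}_{\Hs}.$$
Also $\norm{T}_{L^2\to L^2}\leq C\norm{m}_{\Hs}$. Since $\L$ is injective, these sums converge strongly in $L^2$ to $m(\SL)$, and the weak type estimate follows. Interpolation and duality give the $L^p$ bounds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:criterion}(c)]
We may assume $R=1$. Put $\delta=\frac{n-1}2\geq1$ and $S(\tau)=(1-\tau^2)_+^\delta$. By Lemma \ref{Lem:allowed}\textit{(b)} and \textit{(c)}, it is enough to prove
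\begin{equation}\label{weak}
\big|\{x\in\Omega:|S(\SL)f(x)|>\gamma\}\big|\leq C\norm{f}_1/\gamma,\qquad\gamma>0,
\end{equation}
for $f\in L^1$ vanishing outside $\Omega$. This is trivial unless $\gamma|\Omega|>\norm{f}_1$, which we assume. By convexity, $v(y,2r)\leq2^nv(y,r)$ for $y\in\Omega$.

We first decompose $f$. For $y\in\Omega$, let $j(y)$ be the largest integer $j\geq0$ such that
$$\int_{B(y,2^j)}|f|>\gamma\,v(y,2^j),$$
and let $j(y)=-1$ if there is none. Write $f=\sum_{j\geq-1}f_j$, where $f_j=f\chi_{\{j(y)=j\}}$. Then
\begin{equation}\label{stopping}
\int_{B(y,2^{j+1})}|f|\leq2^n\gamma\,v(y,2^j)\qquad\hbox{if}~j(y)=j.
\end{equation}
Let $X$ be the union of the sets $B(y,2^{j(y)})\cap\Omega$ with $j(y)\geq0$. Vitali's covering lemma and the doubling property give $|X|\leq C\norm{f}_1/\gamma$.

Next we decompose $S$. Let $j\geq0$, $\tau\geq0$ and $w=2^j|\tau-1|$. Take an even Schwartz function $\varphi$ such that $\widehat\varphi$ equals $1$ near the origin and is supported in $[-\frac14,\frac14]$. Set $S_j=S*2^j\varphi(2^j\cdot)$. The moments of $\varphi$ of positive order vanish, and $|S^{(k)}(\tau)|\leq C_k|1-\tau|^{\delta-k}$ for $\tau\neq1$. Taylor's formula then gives
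$$|S(\tau)-S_j(\tau)|\leq C2^{-j\delta}(1+w)^{-n-1}.$$
Moreover $|S'(\tau)|+|S_j'(\tau)|\leq C2^{j(1-\delta)}$ when $w\leq1$. Define
$$a_j=S_j-\frac{S_j(1)}{G_{2^j,1}(1)}\,G_{2^j,1},\qquad b_j(\tau)=\nu(2^j(\tau-1))+\nu(2^j(\tau+1)),$$
where $\nu=g*\jb{\cdot}^{-n}$. Both functions are even and have Fourier transform supported in $[-2^{j-2},2^{j-2}]$. We have $b_j(\tau)\sim(1+w)^{-n}$, $|S_j(1)|\leq C2^{-j\delta}$ and $a_j(1)=S(1)=0$. Therefore $|S-a_j|\leq C2^{-j\delta}\min\{w,w^{-1}\}\,b_j$ on $[0,\infty)$. In other words,
\begin{equation}\label{Tao}
S=a_j+2^{-j\delta}\eta_jb_j,\qquad\sup_{\tau\geq0}\sum_{j\geq0}|\eta_j(\tau)|^2\leq C.
\end{equation}

By \eqref{speed}, $a_j(\SL)f_j=0$ a.e. in $\Omega\setminus X$. By \eqref{Plancherel},
$$v(y,2^j)\|K_{b_j}(\cdot,y)\|_2^2\leq C2^{j(n-1)}.$$
The functions $K_{b_j}(\cdot,y)$ and $K_{b_j}(\cdot,y')$ have disjoint supports when $|y-y'|>2^j$. Expanding the square, and using the symmetry in $y,y'$ and \eqref{stopping}, we obtain
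\begin{align*}
\|b_j(\SL)f_j\|_2^2&\leq\int\|K_{b_j}(\cdot,y)\|_2^2\,|f_j(y)|\int_{B(y,2^{j+1})}|f(y')|\,dy'\,dy\\
&\leq C\gamma\,2^{j(n-1)}\norm{f_j}_1.
\end{align*}
The same computation with $g$ in place of $b_j$ gives $\|g(\SL)f_{-1}\|_2^2\leq C\gamma\norm{f}_1$. Since $|S|\leq g$, this also bounds $\|S(\SL)f_{-1}\|_2^2$.

Finally, by \eqref{Tao}, the spectral theorem and $2\delta=n-1$,
$$\|S(\SL)f\|_{L^2(\Omega\setminus X)}^2\leq C\gamma\norm{f}_1+C\sum_{j\geq0}2^{-2j\delta}\|b_j(\SL)f_j\|_2^2\leq C\gamma\norm{f}_1.$$
Chebyshev's inequality and the bound for $|X|$ prove \eqref{weak}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Holder}]
Let $\norm{m}_{\Hs}=1$. With $m_j$ as above, write $m_j(\SL)=T_jQ_{2^{-j}}$. The multiplier of $T_j$, evaluated at $2^j\tau$, is $\psi(\tau)m(2^j\tau)e^\tau/\tau$. Theorem \ref{Thm:criterion}\textit{(a)} gives
$$\norm{Q_tT_j}_{L^\infty\to L^\infty}\leq C\,2^jt\,e^{-2^jt/8},\qquad\big\|e^{4^{-j}\L}T_j\big\|_{L^\infty\to L^\infty}\leq C.$$
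For $f\in L^2$ we have $m(\SL)f=\sum_jT_jQ_{2^{-j}}f$. Hence
\begin{equation}\label{Holder sum}
\|Q_tm(\SL)f\|_\infty\leq C[f]_\alpha\sum_{j\in\mathbb Z}2^jt\,e^{-2^jt/8}\,2^{-j\alpha}\leq Ct^\alpha[f]_\alpha.
\end{equation}

Now let $V\in RH_q$, $q>n$, and let $\rho$ be the critical radius function of Z. Shen \cite{Shen}. It satisfies $\rho(x)\leq C\jb{x}$. The space $BMO^\alpha_\L$ consists of the $\alpha$-H\"older functions with $|f|\leq C\rho^\alpha$, see \cite{BHS}. We use two known facts. First, $e^{-t\L}1(x)\leq C\min\{1,\rho(x)/\sqrt t\}$, by \cite[Lemma~4.2]{MSTZ}. Second, for measurable $f$ with $|f|\leq C\rho^\alpha$, the norm $\norm{f}_{BMO^\alpha_\L}$ is comparable to $[f]_\alpha$, by \cite[Theorem~1.3]{MSTZ2}.

For $f\in BMO^\alpha_\L$ we define $m(\SL)f$ by the same series as before. Factoring out $e^{-4^{-j}\L}$, we find
$$|T_jQ_{2^{-j}}f(x)|\leq C[f]_\alpha\,2^{-j\alpha}\min\{1,2^j\rho(x)\}.$$
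So the series converges absolutely and is dominated by $C[f]_\alpha\rho^\alpha$. The kernel of $Q_t$ is bounded by $Ct(t+|x-y|)^{-n-1}$, hence $Q_t$ can be applied term by term. Thus \eqref{Holder sum} holds for $f$, and the second fact completes the proof.
\end{proof}

\begin{rem}[Optimality]\label{Rem:sharp}
We recall the usual transplantation argument, see \cite{KST}. As $R\to\infty$, the operators $-\Delta+R^{-2}V(\cdot/R)$ converge to $-\Delta$ in the strong resolvent sense. So a uniform $L^1$ or weak type $(1,1)$ bound for $S_R^\delta$, $\delta>0$, implies the same bound for $(1+\Delta)_+^\delta$. The kernel of this operator oscillates with amplitude $|x|^{-(n+1)/2-\delta}$. It is not in $L^1$ for $\delta\leq\frac{n-1}2$, and it is not in $L^{1,\infty}$ for $\delta<\frac{n-1}2$. In particular, \textit{(a)} and \textit{(b)} of Theorem \ref{Thm:criterion} fail for $s<n/2$.
\end{rem}

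\section{Applications}\label{Section:applications}

We now prove Theorems \ref{Thm:convex} and \ref{Thm:others}. The symbols $B=B(y,r)$, $\lambda$, $u$, $f$ and $\N$ have the same meaning as in \eqref{force}.

\subsection{Convex potentials}

A convex function on $\Real^n$ is locally Lipschitz, so we take $V_0=V$, $W=0$ and $\Omega_\lambda=\{V<\lambda^2\}$. There is nothing to check if $B\cap\Omega_\lambda$ is empty.

\begin{prop}\label{Prop:convex}
Let $V\geq0$ be convex, and let $\ell_0>0$ be the inradius of $B\cap\Omega_\lambda$. Then
$$\ell_0\int|\nabla V|\,u^2\leq C_n\,\N^2\qquad\hbox{and}\qquad r\,\frac{|B\cap\Omega_\lambda|}{|B|}\leq n\ell_0.$$
\end{prop}

\begin{proof}
Let $B(x_0,\ell_0)\subset B\cap\Omega_\lambda$. If $V$ is differentiable at $x$ and $z\in B(x_0,\ell_0)$, then
$$\lambda^2\geq V(z)\geq V(x)+\nabla V(x)\cdot(z-x).$$
Taking the supremum over $z$ and using $V(x)\geq0$, we get
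\begin{equation}\label{convexity}
\ell_0|\nabla V(x)|\leq\lambda^2+(x-x_0)\cdot\nabla V(x).
\end{equation}
The choice $a(x)=\frac12|x-x_0|^2$ in \eqref{commutator} is the virial identity
$$\int u^2\,(x-x_0)\cdot\nabla V=2\norm{\nabla u}_2^2-\int f\big(2(x-x_0)\cdot\nabla u+nu\big).$$
We have $|x-x_0|\leq2r$ on $B$, $\norm{f}_2\leq\N/r$ and $\norm{u}_2\leq r\N$. By \eqref{energy}, the right hand side is at most $C_n\N^2$. Together with \eqref{convexity}, this proves the first inequality.

For the second, let $K=B\cap\Omega_\lambda$. The sets $\{x\in K:\operatorname{dist}(x,\partial K)>t\}$, $0<t<\ell_0$, are convex subsets of $B$. Their perimeters therefore do not exceed the perimeter $n|B|/r$ of $B$. The coarea formula gives $|K|\leq n\ell_0|B|/r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:convex}]
The two inequalities of Proposition \ref{Prop:convex} give the force condition with $A=nC_n$.

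If $\L\phi=\lambda^2\phi$ and $\norm{\phi}_2=1$, then $\Omega_\lambda\neq\emptyset$ and $|\phi(y)|^2\leq\mu_y(\{\lambda\})$. Proposition \ref{Prop:cluster} with $\ell=\ell_0$ bounds this by $C\lambda^{n-1}/\ell_0$. As $r\to\infty$, $\ell_0$ tends to the inradius of $\Omega_\lambda$, and \eqref{sup bound} follows.
\end{proof}

\begin{rem}
The restriction $n\geq3$ is essential in Proposition \ref{Prop:cluster}. In the plane, take $V=\frac12+|x|/r$, $\lambda=1$ and $y=0$. Then $\ell_0=r/2$, but by scaling the ground state satisfies $|\phi(0)|^2\sim r^{-2/3}$. The planar case of Theorem \ref{Thm:criterion} for convex potentials would need a different argument.
\end{rem}

\subsection{Confining potentials}

Let $V$ be as in Theorem \ref{Thm:others}\textit{(i)} and put $D=(1+\lambda)^{2/\kappa}$. We can take $\Omega_\lambda=B(0,C_1D)$ for a large constant $C_1$. Then the number $\ell$ of Definition \ref{Defn:force} is at most $CD$. By Young's inequality,
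$$\ell\,|\nabla V_0|+\ell^2W^2\leq C\big(D^\kappa+\jb{x}^\kappa\big)\leq C(1+\lambda^2+V).$$
The operator $\L$ has compact resolvent and is injective, so $\L\geq c_0>0$. Hence \eqref{energy} gives
$$\int(1+\lambda^2+V)\,u^2\leq C\N^2.$$
This is the force condition, and Theorem \ref{Thm:criterion} applies.

\subsection{Coulomb repulsion}

Let $U=U_0+W$ be as in Theorem \ref{Thm:others}\textit{(ii)}. For $k\geq1$ set
$$h_k(t)=\min\{1/t,k\},\qquad Z_k=\sum_{i<j}h_k(|x_i-x_j|).$$
We check the force condition for $U+Z_k$, uniformly in $k$, with $V_0=U_0+Z_k$. We use the sets $\Omega_\lambda$ chosen above for $U$, or $\Omega_\lambda=\Real^n$ if $U=0$. Since $Z_k\geq0$, the previous subsection shows that
\begin{equation}\label{trap}
\ell\int|\nabla U_0|\,u^2+\ell^2\norm{Wu}_2^2\leq C\N^2.
\end{equation}

To control $\nabla Z_k$ we follow Lavine's treatment of repulsive interactions \cite{Lavine}. In \eqref{commutator} take
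$$a=\sum_{i<j}\big(\varepsilon^2+|x_i-x_j|^2\big)^{1/2}.$$
This function is convex, $\Delta^2a\leq0$, $|\nabla a|\leq C$ and $0\leq\Delta a\leq C\sum_{i<j}|x_i-x_j|^{-1}$. By Hardy's inequality in $\Real^3$ and \eqref{energy}, $\norm{2\nabla a\cdot\nabla u+u\Delta a}_2\leq C\N$.

We have $\nabla_{x_i}a=\sum_l\theta(x_i-x_l)$, where $\theta(z)=z(\varepsilon^2+|z|^2)^{-1/2}$ is a monotone vector field. Hence every term in the sum
$$(x_i-x_j)\cdot\big(\nabla_{x_i}a-\nabla_{x_j}a\big)=\sum_l(x_i-x_j)\cdot\big(\theta(x_i-x_l)-\theta(x_j-x_l)\big)$$
is nonnegative. Keeping only $l=i$ and $l=j$, and using $h_k'\leq0$, we get
$$-\nabla a\cdot\nabla Z_k\geq2\sum_{i<j}\big|h_k'(|x_i-x_j|)\big|\,|\theta(x_i-x_j)|.$$
Insert this in \eqref{commutator} and let $\varepsilon\to0$. By \eqref{trap} and $\ell\leq r$,
$$\int|\nabla Z_k|\,u^2\leq C\int|\nabla U_0|\,u^2+C\big(\norm{f}_2+\norm{Wu}_2\big)\N\leq\frac{C}{\ell}\,\N^2.$$
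Thus Theorem \ref{Thm:criterion} holds for $\L_k=-\Delta+U+Z_k$, with constants independent of $k$.

By monotone convergence of the quadratic forms, $\L_k\to\L$ in the strong resolvent sense. The multipliers in Theorem \ref{Thm:criterion} are bounded and continuous on $(0,\infty)$, and $\L$ is injective. So the corresponding operators converge strongly in $L^2$, and the estimates pass to the limit by Fatou's lemma. This completes the proof of Theorem \ref{Thm:others}.

\begin{thebibliography}{99}

\bibitem{AB} P. Auscher and B. Ben Ali, Maximal inequalities and Riesz transform estimates on $L^p$ spaces for Schr\"odinger operators with nonnegative potentials, \textit{Ann. Inst. Fourier} \textbf{57} (2007), 1975--2013.

\bibitem{BHS} B. Bongioanni, E. Harboure and O. Salinas, Weighted inequalities for negative powers of Schr\"odinger operators, \textit{J. Math. Anal. Appl.} \textbf{348} (2008), 12--27.

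\bibitem{CLWY} P. Chen, J. Li, L. Ward and L. Yan, Weak-type endpoint bounds for Bochner--Riesz means for the Hermite operator, \textit{C. R. Math. Acad. Sci. Paris} \textbf{360} (2022), 111--126.

\bibitem{COSY} P. Chen, E. M. Ouhabaz, A. Sikora and L. Yan, Restriction estimates, sharp spectral multipliers and endpoint estimates for Bochner--Riesz means, \textit{J. Anal. Math.} \textbf{129} (2016), 219--283.

\bibitem{Christ} M. Christ, Weak type endpoint bounds for Bochner--Riesz multipliers, \textit{Rev. Mat. Iberoamericana} \textbf{3} (1987), 25--31.

\bibitem{DM} X. T. Duong and A. McIntosh, Singular integral operators with non-smooth kernels on irregular domains, \textit{Rev. Mat. Iberoamericana} \textbf{15} (1999), 233--265.

\bibitem{DOS} X. T. Duong, E. M. Ouhabaz and A. Sikora, Plancherel-type estimates and sharp spectral multipliers, \textit{J. Funct. Anal.} \textbf{196} (2002), 443--485.

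\bibitem{FL} D. Fan and Z. Liu, Noncommutative Bochner--Riesz means for anharmonic oscillators, arXiv:2612.34754.

\bibitem{Hebisch} W. Hebisch, A multiplier theorem for Schr\"odinger operators, \textit{Colloq. Math.} \textbf{60/61} (1990), 659--664.

\bibitem{Kato} T. Kato, Schr\"odinger operators with singular potentials, \textit{Israel J. Math.} \textbf{13} (1972), 135--148.

\bibitem{KST} C. E. Kenig, R. J. Stanton and P. A. Tomas, Divergence of eigenfunction expansions, \textit{J. Funct. Anal.} \textbf{46} (1982), 28--44.

\bibitem{KT} H. Koch and D. Tataru, $L^p$ eigenfunction bounds for the Hermite operator, \textit{Duke Math. J.} \textbf{128} (2005), 369--392.

\bibitem{KTZ} H. Koch, D. Tataru and M. Zworski, Semiclassical $L^p$ estimates, \textit{Ann. Henri Poincar\'e} \textbf{8} (2007), 885--916.

\bibitem{Lavine} R. Lavine, Commutators and scattering theory. I. Repulsive interactions, \textit{Comm. Math. Phys.} \textbf{20} (1971), 301--323.

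\bibitem{MSTZ} T. Ma, P. R. Stinga, J. L. Torrea and C. Zhang, Regularity estimates in H\"older spaces for Schr\"odinger operators via a $T1$ theorem, \textit{Ann. Mat. Pura Appl.} \textbf{193} (2014), 561--589.

\bibitem{MSTZ2} T. Ma, P. R. Stinga, J. L. Torrea and C. Zhang, Regularity properties of Schr\"odinger operators, \textit{J. Math. Anal. Appl.} \textbf{388} (2012), 817--837.

\bibitem{Morawetz} C. S. Morawetz, Time decay for the nonlinear Klein--Gordon equation, \textit{Proc. Roy. Soc. London Ser. A} \textbf{306} (1968), 291--296.

\bibitem{Ouhabaz} E. M. Ouhabaz, $\mathcal R$-boundedness of Riesz transforms and spectral multipliers of Schr\"odinger operators, arXiv:2610.19463.

\bibitem{PV} B. Perthame and L. Vega, Morrey--Campanato estimates for Helmholtz equations, \textit{J. Funct. Anal.} \textbf{164} (1999), 340--355.

\bibitem{Shen} Z. Shen, $L^p$ estimates for Schr\"odinger operators with certain potentials, \textit{Ann. Inst. Fourier} \textbf{45} (1995), 513--546.

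\bibitem{Sikora} A. Sikora, Riesz transform, Gaussian bounds and the method of wave equation, \textit{Math. Z.} \textbf{247} (2004), 643--662.

\bibitem{Tao} T. Tao, Weak-type endpoint bounds for Riesz means, \textit{Proc. Amer. Math. Soc.} \textbf{124} (1996), 2797--2805.

\bibitem{Thangavelu} S. Thangavelu, \textit{Lectures on Hermite and Laguerre Expansions}, Princeton University Press, 1993.

\end{thebibliography}

\end{document}
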